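\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill$\Box$\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}

\title{The tunnel ionization law for hydrogen in a low-frequency laser pulse}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a hydrogen atom, initially in its ground state, in an analytic laser
pulse of small amplitude $F$ and frequency $\omega$. An artificial interface,
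which switches the field off inside the tunnelling barrier, is combined with a
complex deformation of time and is afterwards removed. This gives a reduced
equation for the population of the ground state under the exact dynamics. As a
consequence, the quasi-static (ADK) formula for the ionization probability
holds with relative error $o(1)$ when $\omega=o(F^{3/2})$, for pulses as long as
the exponentially large lifetime of the atom. At $\omega\asymp F^{3/2}$ the
formula fails in general, by a factor which we compute.
\end{abstract}

\section{Introduction}

A constant electric field of strength $F$ turns the ground state of hydrogen
into a resonance \cite{GG,He}. In atomic units its width is asymptotic to
\begin{equation}\label{LL}
\Gamma_0(F)=\frac4F\,e^{-2/(3F)} .
\end{equation}
This formula goes back to Oppenheimer and to Landau and Lifshitz \cite{LL}, and
was proved by Harrell and Simon \cite{HS}. The field $\cE(t)$ of a laser pulse is
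not constant. Since the works of Keldysh \cite{Ke}, of Perelomov, Popov and
Terent'ev \cite{PPT,PP}, and of Ammosov, Delone and Krainov \cite{ADK}, it is
accepted that a pulse of low frequency ionizes the atom with probability
\begin{equation}\label{ADK}
1-\exp\Big(-\int_\R\Gamma_0(|\cE(t)|)\,dt\Big).
\end{equation}
This law is a basic tool of strong-field physics; see the review \cite{Po}. Its
derivations are formal, including the systematic adiabatic theory of \cite{TM},
which excludes Coulomb tails, and the matching method of \cite{TS}. To our
knowledge, (\ref{ADK}) has not been deduced rigorously from the Schr\"odinger
equation in any range of frequencies.

Rigorous work on ionization by pulses includes the upper and lower bounds of
\cite{FKS} and the high-intensity limit of \cite{FPS}. These do not reach the
tunnelling regime. The adiabatic theorems for resonances in \cite{AF,EH} hold on
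times much shorter than the lifetime, and the application to the Stark effect in
\cite{AF} assumes a bound on the complex-dilated propagator. The lifetime scale
is reached for one-dimensional shape resonances in \cite{Pe,FMN1,FMN2,HMS}. Three
further difficulties arise for (\ref{ADK}). The time-dependent potential is
unbounded. The field can drive the emitted electron back to the nucleus. Finally,
when $\omega$ is a power of $F$, the quantity to be computed is smaller than every
power of the adiabatic parameter.

In this paper we prove (\ref{ADK}) and find the frequency at which it stops being
true. The strategy comes from the treatment by Faraj, Mantile and Nier
\cite{FMN1,FMN2} of the charge in a quantum well. They alter the Hamiltonian at an
artificial interface so that a complex-deformed evolution becomes contractive.
They then express the resonant state through the Green's function of the operator
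with the well filled, and obtain a reduced equation by decomposing the solution
along this state. Here the interface cuts off the field, and the deformation acts
on time instead of space. The artificial operator serves only to build a
comparison state, so the result concerns the physical Hamiltonian.

The construction makes rigorous the imaginary time method of \cite{PPT,PP}, to
which the computation of the Coulomb factor along the tunnelling path is due. We
also use exponentially accurate adiabatic iterations as in \cite{JP,Ne}, path
integral estimates for tunnelling as in \cite{Si2}, and propagation observables
as in \cite{SS}.

\section{The model}

On $L^2(\R^3)$, with $p=-i\nabla$, let
\begin{equation}
H(t)=H_0-\cE(t)\cdot x,\qquad H_0=\tfrac12p^2+V,\qquad V=-\frac1{|x|},\qquad
\cE(t)=Ff(\omega t).
\end{equation}
The ground state $\varphi=\pi^{-1/2}e^{-|x|}$ of $H_0$ has energy $-1/2$, and the
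rest of the spectrum lies in $[-1/8,\infty)$. Conjugation by
$\exp(ix\cdot\int\cE)$ gives generators with the fixed domain $H^2$. Hence $H(t)$
has a unitary propagator $U(t,t')$, which preserves $\{u\in H^2:\ xu\in L^2\}$.
Duhamel's formula gives
\begin{equation}\label{Cook}
\|U(t,t')\varphi-e^{i(t-t')/2}\varphi\|\le C\int_{t'}^t|\cE| .
\end{equation}
For an integrable pulse, the solution
$\psi(t)=\lim_{t'\to-\infty}e^{it'/2}U(t,t')\varphi$ is therefore well defined. We
study the population of the ground state and the ionization probability,
\begin{equation}
A(t)=|\la\varphi,\psi(t)\ra|^2,\qquad
P_{\rm ion}=\lim_{r\to\infty}\liminf_{t\to+\infty}\|1_{|x|>r}\psi(t)\|^2 .
\end{equation}
The limit $A(\infty)$ exists by (\ref{Cook}). Set
\begin{equation}
\kappa=\frac{\omega^2}{F^3},\qquad k=-\frac{f\cdot f''}{15}-\frac{|f'|^2}{45},\qquad
\Gamma(t)=\Gamma_0(|\cE(t)|)\,e^{\kappa k(\omega t)},\qquad
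\Lambda=\int_\R\Gamma\,dt,
\end{equation}
with $\Gamma_0(0)=0$. We let $F\to0$, with $f$ fixed and $\omega=\omega(F)$, under
the following assumptions.

\begin{description}
\item[h1)] The profile $f$ is holomorphic in a strip around $\R$, where
$|f(s)|\le Ce^{-c|\re s|}$.
\item[h2)] The pulse is transverse, $f(\R)\subset\R^2\times\{0\}$, and
$\max_\R|f|=1$. The finitely many points where $|f|=1$ are denoted by
$s_1<\dots<s_n$.
\item[h3)] The parameter $\kappa$ stays bounded.
\item[h4)] The integral $\Lambda$ stays bounded.
\item[Notation] a) We put $L=1/F$, $\eps=e^{-L/3}$ and $\gamma=\omega L$. The
last quantity is the Keldysh parameter, and $\gamma^2=\kappa F$.\newline
b) $X\prec Y$ means $|X|\le L^CY$ for small $F$, with $C$ independent of $F$,
$\omega$ and the variables. $O(F^\infty)$ means $O(F^N)$ for every $N$.\newline
c) $\zeta$ is a smooth nonincreasing function, equal to $1$ on $(-\infty,1]$ and
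to $0$ on $[2,\infty)$. The norm of $\Sigma^m$ is
$\sum_{|\alpha|+|\beta|\le m}\|x^\alpha\partial^\beta u\|$. Scalar products are
antilinear on the left.
\end{description}

\begin{theorem}\label{Th}
Assume (h1)--(h4). The following statements hold as $F\to0$.

\noindent$i)$ We have $\sup_{t\in\R}|A(t)-a(t)|\to0$, where $a$ solves the reduced
equation
\begin{equation}
\partial_ta(t)=-\Gamma(t)\,a(t),\qquad a(-\infty)=1 .
\end{equation}
$ii)$ Both $P_{\rm ion}$ and $1-A(\infty)$ are equal to
$(1+o(1))(1-e^{-\Lambda})$.

\noindent$iii)$ If $\omega=o(F^{3/2})$, the ratio of $P_{\rm ion}$ to (\ref{ADK})
tends to $1$. If all the numbers $d_j=-|f|''(s_j)$ are nonzero, this condition on
$\omega$ is also necessary, and
\begin{equation}\label{Laplace}
\Lambda=(1+o(1))\,\frac4\omega\Big(\frac{3\pi}F\Big)^{1/2}e^{-2/(3F)}
\sum_{j=1}^n\frac{e^{\kappa k(s_j)}}{\sqrt{d_j}} .
\end{equation}
\end{theorem}

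The theorem covers linear, elliptic and circular polarization, with a Gaussian or
hyperbolic secant envelope for instance. No condition is imposed to prevent
recollisions. For nondegenerate maxima, (h3)--(h4) read
\[
F^{-1/2}e^{-2/(3F)}\lesssim\omega\lesssim F^{3/2}.
\]
At the lower end a finite fraction of the atom is ionized. At the upper end
$P_{\rm ion}$ is exponentially small, and $ii)$ still gives its prefactor. The
correction $e^{\kappa k}$ agrees with the term of order $\gamma^2$ in the exponent
predicted in \cite{Ke,PPT}. We make no claim for $\omega\gg F^{3/2}$. Formula
(\ref{LL}) is not assumed; it comes out of the computation.

We have $\Gamma\ge cL\eps^2$ on an interval of length $\sqrt F/\omega$, and
$\Gamma=O(F^\infty)\eps^2|f|$ where $1-|f|^2\ge F^{2/3}$. Hence
\begin{equation}\label{sizes}
\frac{\eps^2}\omega\le\Lambda\le C,\qquad
\int_{1-|f(\omega t)|^2\ge F^{2/3}}\Gamma\,dt=o(\Lambda).
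\end{equation}
The comparison state is built in Sections \ref{S3} and \ref{S4}. Section \ref{S5}
treats the exact dynamics and ends with the proof of Theorem \ref{Th}.

\section{Properties of the auxiliary Hamiltonians}\label{S3}

At the peak of the pulse, the exit of the barrier is at distance about $L/2$ from
the nucleus. We place the interface halfway and set
\[
H^\flat(t)=H_0-\cE(t)\cdot x^\flat,\qquad x^\flat=x\,1_{|x|\le L/4}.
\]
This operator keeps a spectral gap, also at complex times.

\begin{lemma}\label{Lad}
There are $c>0$ and holomorphic functions $u(t)\in H^2$, $E(t)\in\mathbb C$ on
$|\im t|<c/\omega$ such that $r=(H^\flat-E-i\partial_t)u$ satisfies
$\|r\|\le e^{-c/\omega}$, and
\[
\|u-\varphi\|_{H^2}\le CFe^{-c|\re\omega t|},\qquad
|E+\tfrac12|\le CF^2e^{-c|\re\omega t|}.
\]
\end{lemma}

\begin{proof}
Put $s=\omega t$ and $Q=1-|\varphi\ra\la\varphi|$. On a strip $|\im s|<2\delta$ we
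have $\|\cE\cdot x^\flat\|\le0.26$. The gap of $H_0$ is $3/8$, so
$Q(H^\flat+\frac12)Q$ has an inverse $\mathcal R$ on the range of $Q$, with
$\|\mathcal R\|\le9$. It is also uniformly bounded from $L^2$ to $H^2$. Let
$e(q)=-\la\varphi,\cE\cdot x^\flat q\ra$, and note that $e(\varphi)=0$ by parity.
Define
\[
q_0=0,\qquad q_{m+1}=\mathcal R\,\mathcal B(q_m),\qquad
\mathcal B(q)=\cE\cdot x^\flat\varphi+e(q)q+i\omega\partial_sq .
\]
Let $\|q\|_m$ be the supremum of $e^{c|\re s|}\|q(s)\|$ over
$|\im s|<2\delta-40m\omega$. Cauchy's inequality gives
$\omega\|\partial_sq\|_{m+1}\le\|q\|_m/30$. Moreover $\|q_1\|_0\le CF$ and
$|e(q)|\le CF\|q\|$. By induction, $\|q_{m+1}-q_m\|_{m+1}\le2^{-m}CF$. Take
$m=\lfloor\delta/(40\omega)\rfloor-1$, $u=\varphi+q_m$ and $E=-\frac12+e(q_m)$. Then
$r=\mathcal B(q_{m-1})-\mathcal B(q_m)$, and the estimates follow after decreasing
$c$.
\end{proof}

\subsection{The kernels of the deformed evolutions}

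We fill the well at the slowly growing scale $\rho=\sqrt{\log L}$:
\[
W=\zeta(|x|/\rho)V,\qquad V^\sharp=V-W,\qquad
|\partial^\alpha V^\sharp|\le C_\alpha(\rho+|x|)^{-1-|\alpha|}.
\]
Let $t$ belong to the strip $\mathcal T=\{|\im t|<F/\omega\}$, and let $0<\ell\le2L$.
By the Feynman--Kac formula \cite{Si1}, the propagator $S(t,\ell)$ of $H-W-E$ from
the time $t+i\ell$ down to $t$ has the kernel
\begin{equation}\label{FK}
S(t,\ell;x,y)=\frac{e^{-|x-y|^2/2\ell}}{(2\pi\ell)^{3/2}}\,
\mathbb E\exp\int_0^\ell\big(E(t+i\sigma)+\cE(t+i\sigma)\cdot X_\sigma
-V^\sharp(X_\sigma)\big)\,d\sigma .
\end{equation}
Here $X_\sigma=x+\sigma(y-x)/\ell+b(\sigma)$, and $b$ is a Brownian bridge vanishing
at $0$ and $\ell$. Replacing $\cE\cdot X_\sigma$ by $\cE\cdot X_\sigma^\flat$ defines
the propagator $S^\flat$ of $H^\flat-W-E$. Since $f$ is real on $\R$ and
$\gamma^2=O(F)$, we have, with $s=\re\omega t$,
\begin{equation}\label{ref}
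\re f(\omega t+i\omega\sigma)=f(s)+O(F),\qquad
\im f(\omega t+i\omega\sigma)=O(\sqrt F).
\end{equation}
In particular the integrand for $S^\flat$ has real part at most $-\frac14+o(1)$.
Thus the interface makes the deformed evolution a contraction.

\begin{lemma}\label{Lker}
Let $t\in\mathcal T$, $|y|\le2\rho$ and $d=|x-y|$.

\noindent$i)$ If $\ell\le L$, and either $\alpha=0$ or $d\ge1$, then
\[
|\partial_x^\alpha S|\le C_\alpha\,\ell^{-3/2}
\exp\Big(-\frac{d^2}{8\ell}-\frac d8-\frac\ell{40}\Big).
\]
$ii)$ Let also $|x|\le2\rho$. Then $|S-S^\flat|\le Ce^{-0.35L}$ for $\ell\le L$, and
$|S^\flat|\le Ce^{-0.35L}$ for $L\le\ell\le2L$.
\end{lemma}

\begin{proof}
Write $l=\ell/L$. Take the modulus inside the expectation in (\ref{FK}). The
Gaussian variable $\int\re\cE\cdot b$ has variance at most $(1+CF)F^2\ell^3/12$, so
the result is bounded by
\begin{equation}\label{basic}
(2\pi\ell)^{-3/2}\exp\Big(-\frac{d^2}{2\ell}+(1+CF)\frac{ld}2
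-\ell\Big(\frac12-\frac{l^2}{24}-o(1)\Big)\Big).
\end{equation}
For $l\le1$, use $d^2/(4\ell)+0.4\ell\ge0.63d$ and $11/24>0.45$. This gives the
bound $\ell^{-3/2}\exp(-d^2/4\ell-d/8-\ell/20)$. When $d\ge1$, derivatives in $x$
cost a polynomial in $d^2/\ell$ and $\ell$. This proves $i)$.

For $ii)$, the weights of $S$ and $S^\flat$ agree on paths with $\max|X|\le L/4$.
A one-dimensional bridge exceeds the level $h$ with probability $e^{-2h^2/\ell}$.
Using a finite net of directions, we get for every $\delta>0$
\[
\mathbb P(\max|X|\ge zL)\le C_\delta\,e^{-(2-\delta)Lz^2/l},\qquad z\ge1/4 .
\]
The weight of $S^\flat$ has modulus at most $e^{-lL(1/4-o(1))}$. On a path with
$\max|X|=zL$, that of $S$ has modulus at most $e^{-lL(1/2-(1+CF)z-o(1))}$. Now
$l/4+1/(8l)\ge\sqrt2/4>0.353$ for all $l>0$, and
\[
l\Big(\frac12-z\Big)+\frac{2z^2}l\ge\frac l4+\frac1{8l}+\frac2l\Big(z-\frac14\Big)^2
\qquad(l\le1,\ z\ge1/4).
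\]
Take $\delta$ small and sum over slices of width $F$ in $z$. The paths that cross
the interface contribute $O(e^{-0.35L})$ to $S^\flat$ for $l\le2$, and to $S$ for
$l\le1$. The factor $\ell^{-3/2}$ is absorbed by a small part of $L/(8l)$. For
$1\le l\le2$ the other paths are controlled by (\ref{basic}), because
$l/2-l^3/24\ge11/24$.
\end{proof}

\section{A Krein-type formula and expansions for small $F$}\label{S4}

A stationary resonant state solves $\Psi=-(H-W-E)^{-1}W\Psi$. We write the
resolvent as an integral over imaginary time, and stop this integral at the
tunnelling time $L$:
\begin{equation}
G(t,\ell)=-S(t,\ell)\,Wu(t+i\ell),\qquad\Psi(t)=\int_0^LG(t,\ell)\,d\ell .
\end{equation}

\begin{proposition}\label{PK}
The function $\Psi$ is holomorphic on $\mathcal T$ and satisfies
\begin{equation}\label{Krein}
(H-E-i\partial_t)\Psi=W(\Psi-u)-G(t,L).
\end{equation}
On $|x|\le2\rho$ we have $\Psi-u\prec e^{-0.35L}$. Moreover
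$|\partial_x^\alpha\Psi|\le C_\alpha e^{-|x|/8}$ if $\alpha=0$ or $|x|\ge3\rho$. In
particular $\|\Psi-\varphi\|\to0$ uniformly in $t$.
\end{proposition}

\begin{proof}
Lemma \ref{Lad} and the embedding $H^2\subset L^\infty$ give $u=(1+o(1))\varphi$ on
the support of $W$. Thus $|Wu|\le Ce^{-|y|}/|y|$, and the decay estimates follow
by integrating Lemma \ref{Lker} $i)$. The Markov property reads
$G(t-i\delta,\ell+\delta)=S(t-i\delta,\delta)G(t,\ell)$. Its derivative at $\delta=0$
is $(H-W-E-i\partial_t)G=-\partial_\ell G$. Integration in $\ell$ gives
(\ref{Krein}), which also shows that $\Psi\in H^2$.

Duhamel's formula along the segment from $t+2iL$ to $t$ gives
\[
u(t)=S^\flat(t,2L)u(t+2iL)+\int_0^{2L}S^\flat(t,\ell)\,(r-Wu)(t+i\ell)\,d\ell .
\]
The first term is bounded pointwise by $e^{-L/2+o(L)}$. The term containing $r$ is
$\prec e^{-c/\omega}$, because $\|S^\flat\|_{L^2\to L^\infty}\le C\ell^{-3/4}$; recall
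that $1/\omega\ge cL^{3/2}$. By Lemma \ref{Lker} $ii)$, the remaining term differs
from $\Psi$ by $\prec e^{-0.35L}$ on $|x|\le2\rho$.
\end{proof}

Since $0.35>1/3$, the error caused by the interface is negligible compared with
$\eps$. The other term in (\ref{Krein}) is a Gaussian packet at the exit of the
barrier.

\begin{proposition}\label{PG}
Let $t\in\mathcal T$, evaluate $f,f',k$ at $s=\re\omega t$, and write
$x=Lf/2+\sqrt L\,\xi$.

\noindent$i)$ For every $\alpha$,
$\ \partial_x^\alpha G(t,L)\prec\eps\exp\big(-L(1-|f|^2)/7-|\xi|^2/4\big)$.

\noindent$ii)$ If $t$ is real and $1-|f|^2\le2F^{2/3}$, then
$G(t,L)=\beta(t)L^{-3/4}g_t(\xi)$, where
\[
\beta=\sqrt2\,(L/\pi)^{1/4}e^{\Omega},\qquad
\Omega=-\frac L2+\frac{L|f|^2}6+\frac{\kappa k}2+\frac{i\gamma L}8f\cdot f' .
\]
The functions $g_t$ are bounded in the Schwartz space, and uniformly in $t$
\begin{equation}\label{gauss}
\big\|g_t-\pi^{-3/4}e^{-|\xi|^2/2+i\sqrt\kappa f'\cdot\xi/6}\big\|\to0,\qquad
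2\sqrt{\pi L}\,|\beta|^2=(1+o(1))\Gamma .
\end{equation}
\end{proposition}

\begin{proof}
\emph{1. The kernel without potential.} Put $\mathfrak f(v)=f(\omega t+i\gamma v)$
and $\mathcal G(v,v')=\min(v,v')-vv'$. If $V^\sharp$ is omitted and $\ell=L$,
(\ref{FK}) becomes $S_0=(2\pi L)^{-3/2}e^{\Omega_0}$ with
\[
\Omega_0=-\frac{|x-y|^2}{2L}+\int_0^1((1-v)x+vy)\cdot\mathfrak f\,dv
+\frac L2\iint\mathcal G\,\mathfrak f(v)\cdot\mathfrak f(v')\,dv\,dv'-\frac L2+O(F).
\]
For $|y|\le2\rho$, (\ref{ref}) gives
\begin{equation}\label{S0b}
|S_0|\le C\eps\exp\big(-L(1-|f|^2)/6-|\xi|^2/2+C\rho+C|\xi|\big).
\end{equation}
For real $t$ we have $\mathfrak f=f+i\gamma vf'-\gamma^2v^2f''/2+O(\gamma^3)$. The
integrals of $\mathcal G$ against $1,v,v^2,vv'$ are
$\frac1{12},\frac1{24},\frac1{40},\frac1{45}$. Using $\gamma^2L=\kappa$, we obtain
\begin{equation}\label{S0}
\Omega_0=\Omega-\tfrac12|\xi|^2+\tfrac i6\sqrt\kappa\,f'\cdot\xi+y\cdot f
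+o(1)+o(1)\cdot\xi ,
\end{equation}
where the two $o(1)$ do not depend on $\xi$.

\emph{2. Fluctuations of the path.} Apply the Cameron--Martin formula to the
factor $\exp(F\int f\cdot b)$ in (\ref{FK}), and count $\sigma$ from the end point
$y$. This gives
\begin{equation}\label{CM}
S=S_0\,\frac{\mathbb E\,e^{\mathcal N-\cI}}{\mathbb E\,e^{\mathcal N}},\qquad
\cI=\int_0^LV^\sharp(m+b)\,d\sigma,
\end{equation}
where
\[
m(\sigma)=y+\frac\sigma L(x-y)+\frac\sigma2\Big(1-\frac\sigma L\Big)f,\qquad
\mathcal N=F\int_0^L\big(\mathfrak f(1-\sigma/L)-f\big)\cdot b\,d\sigma .
\]
The complex Gaussian variable $\mathcal N$ does not depend on $x,y$, and
$\mathbb E|\mathcal N|^2\le C$ by (\ref{ref}). So $e^{\mathcal N}$ has bounded moments
and $|\mathbb Ee^{\mathcal N}|\ge c$.

We always have $|\cI|\le L/\rho=o(L)$ and $\partial_x^\alpha\cI\prec1$. If
$|f|\le0.9$ or $|\xi|\ge\sqrt L/10$, these losses are absorbed by (\ref{S0b}). This
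proves $i)$, and the Schwartz bounds in $ii)$, in that region.

In the complementary region put $e=f/|f|$. Then $e\cdot x\ge L/3$, so
$3\rho+|m|\ge\rho+\sigma/3$. Hence $\cI_0=\int_0^LV^\sharp(m)\,d\sigma$ is $O(\log L)$
and $\nabla_\xi\cI_0=O(L^{-1/2}\log L)$. Let $Y$ be the supremum of the $\sigma$ with
$|b(\sigma)|>(\rho+\sigma)/6$, or $0$ if there are none. Write
$b(\sigma)=(1-\sigma/L)B(\theta)$, where $B$ is a Brownian motion and
$\theta=\sigma/(1-\sigma/L)$. If $Y>h\ge0$, then $|B(\theta)|>(\rho+h+\theta)/12$ for
some $\theta$. A linear Brownian motion crosses the line $c_1+c_2\theta$ with
probability $e^{-2c_1c_2}$. Therefore $\mathbb P(Y>h)\le Ce^{-c(\rho+h)}$.

For $\sigma>Y$ we have $3\rho+|z|\ge(\rho+\sigma)/6$ at every point $z$ between $m$
and $m+b$. Consequently
\[
|\cI-\cI_0|\le\frac{CY}\rho+C\int_0^L\frac{|b(\sigma)|\,d\sigma}{(\rho+\sigma)^2},
\qquad
|\partial_\xi^\alpha\cI|\le C_\alpha\frac{\log L+Y^{|\alpha|+1}}{L^{|\alpha|/2}}
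\quad(\alpha\ne0).
\]
By Minkowski's inequality, the integral has $L^q(\mathbb P)$ norm at most
$C\sqrt{q/\rho}$. So for every fixed $q$ we have $\mathbb Ee^{q|\cI-\cI_0|}\to1$ and
$\mathbb E|\partial_\xi^\alpha\cI|^q\to0$. It follows that the quotient in (\ref{CM})
equals $e^{-\cI_0}|_{\xi=0}$ times a function which tends to $1$ locally uniformly
in $\xi$, and whose $\xi$-derivatives of each order are $O(e^{|\xi|})$. All this is
uniform in $y$ and $t$. This completes the proof of $i)$.

\emph{3. The Coulomb factor.} Let $1-|f|^2\le2F^{2/3}$ and $\xi=0$, so that
$m=(1-\sigma/L)y+\sigma(1-\sigma/2L)f$. For $\sigma\le L^{1/3}$ we have
$m=y+\sigma e+O(F^{1/3})$. The rest of $-\cI_0$ is
\[
\int_{L^{1/3}}^L\frac{d\sigma}{\sigma(1-\sigma/2L)}+o(1)=\log\frac{2L}{L^{1/3}}+o(1).
\]
Thus $e^{-\cI_0}=(1+o(1))\,2L\rho^{-1}j(y/\rho)$, with the positive continuous
function
\[
j(z)=\lim_{M\to\infty}\frac1M\exp\int_0^M\frac{1-\zeta(|z+\sigma e|)}{|z+\sigma e|}\,d\sigma .
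\]
The function $h\mapsto hj(he)$ has derivative $\zeta(h)j(he)$. It vanishes at $0$
and equals $1$ for $h\ge2$, so $\int_0^\infty\zeta(h)j(he)\,dh=1$. For $h>0$, the
measure $\rho h\,e^{-\rho h(1-\nu\cdot e)}d\nu$ on the unit sphere has mass at most
$2\pi$ and tends to $2\pi\delta_e$. With $y=\rho h\nu$, dominated convergence gives
\[
-\int W(y)\varphi(y)\,e^{y\cdot f-\cI_0}\,dy=(1+o(1))\,4\sqrt\pi\,L .
\]
The integrand is positive, so the uniform relative errors of Steps 1 and 2, and
that in $u=(1+o(1))\varphi$, can be integrated against it. Since
$4\sqrt\pi L(2\pi L)^{-3/2}e^\Omega=\beta\,(\pi L)^{-3/4}$, the statements on $g_t$
follow from (\ref{S0}).

Finally, $2\sqrt{\pi L}|\beta|^2=4L\exp(-L+L|f|^2/3+\kappa k)$, and
$1-|f|^2/3=2/(3|f|)+O(F^{4/3})$.
\end{proof}

\section{Adiabatic evolution of $A(t)$}\label{S5}

From now on $t$ is real. Set
\[
\Phi=\frac\Psi{\|\Psi\|},\qquad R_0=-\frac{G(t,L)}{\|\Psi\|},\qquad
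R_1=\frac{W(\Psi-u)}{\|\Psi\|},\qquad R=R_0+R_1 .
\]
The number $\lambda=\la\Phi,(H-i\partial_t)\Phi\ra$ is real. By (\ref{Krein}),
$\lambda=\re(E+\la\Phi,R\ra)=-\frac12+O(F^2)$, and
\begin{equation}
\cD\Phi=R-\la\Phi,R\ra\Phi,\qquad\cD=H-\lambda-i\partial_t .
\end{equation}
By Cauchy's inequality in $\mathcal T$, the time derivatives of $\Phi,R_0,R_1,\lambda$
obey the bounds of Section \ref{S4} with an extra factor $\prec\omega$. We multiply
$U$ by a phase, so that it becomes the propagator of $H-\lambda$.

Let $T=L^2/\omega$. For $f=0$ we would have
$\Psi=\varphi-e^{-L(H_0-W+1/2)}\varphi$, where $H_0-W\ge-1/\rho$. On the vertical
segments above $\pm T$, the quantities $\cE$, $u-\varphi$ and $E+\frac12$ are
$O(e^{-cL^2})$. Hence (\ref{FK}) and (\ref{sizes}) give
\begin{equation}\label{ends}
\|\Phi(\pm T)-\varphi\|+\int_{|t|>T}|\cE|\le Ce^{-0.4L}=o(\Lambda^{1/2}).
\end{equation}

We need a second filled operator, in which the Coulomb force is everywhere much
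smaller than $F$. Let $W^\natural=\zeta(40|x|/L)V$, and let $U^\natural$ be the
propagator of $H-W^\natural-\lambda$. Consider an interval on which
$e\cdot f(\omega t)\ge1/200$ for some unit vector $e$. Take $\tau\le t$ in this
interval, and a point $y$ with $|y|\le L$ and $e\cdot y\ge L/3$. Put
\[
\theta=F(t-\tau),\qquad p_c(t)=\int_\tau^t\cE,\qquad x_c(t)=y+\int_\tau^tp_c,
\]
and define $\chi_\theta(\xi)$ by
\begin{equation}\label{frame}
U^\natural(t,\tau)\Big[\chi_0\Big(\frac{\cdot-y}{\sqrt L}\Big)\Big](x)
=e^{ip_c\cdot x+i\int_\tau^t(\lambda-p_c^2/2)}\,
\chi_\theta\Big(\frac{x-x_c}{\sqrt L}\Big).
\end{equation}

\begin{lemma}\label{Lprop}
Let $\eta=-i\nabla_\xi$. There is a real number $\vartheta=O(\theta)$ such that, for
fixed $m,j$ and small $F$,
\begin{align}
\|\la\xi\ra^m\chi_\theta\|_{H^j}&\le C\la\theta\ra^{m+1/4}\|\chi_0\|_{\Sigma^{m+j}},
\label{mom}\\
\|\chi_\theta-e^{i\vartheta}e^{-i\theta\eta^2/2}\chi_0\|_{H^2}
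&\le C\sqrt F\,\|\chi_0\|_{\Sigma^4}.\label{free}
\end{align}
\end{lemma}

\begin{proof}
A direct computation gives $i\partial_\theta\chi=(\eta^2/2+\mathcal V(z))\chi$, where
$z=Fx_c+\sqrt F\xi$ and $\mathcal V(z)=-(1-\zeta(40|z|))/|z|$. Since
$e\cdot Fx_c\ge1/3+\theta^2/400$, we have
$\la z\ra^{-1}\le C\la\xi\ra\la\theta\ra^{-2}$. Put
$Y=\mathcal V(z)-\mathcal V(Fx_c)$; the subtracted term produces the phase
$\vartheta$. The derivatives of $\mathcal V$ are $O(\la z\ra^{-2})$, and
$|\mathcal V(z)-\mathcal V(z')|\le C|z-z'|\la z\ra^{-1}\la z'\ra^{-1}$. Therefore
\[
|\partial_\xi^\alpha Y|\le C_\alpha\sqrt F\,\frac{\la\xi\ra}{\la\theta\ra^2}
\quad(\alpha\ne0),\qquad
|\partial_\xi^\alpha Y|\le C_\alpha\sqrt F\,\frac{\la\xi\ra^2}{\la\theta\ra^4}
\quad(\text{all }\alpha).
\]
The operators $\eta$ and $\xi-\theta\eta$ commute with $i\partial_\theta-\eta^2/2$. Let
$n_m(\theta)$ be the sum of $\|M\chi_\theta\|$ over all products $M$ of at most $m$
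components of $\eta$ and $(\xi-\theta\eta)/\la\theta\ra$. The commutator $[M,Y]$ is a
sum, with bounded coefficients, of derivatives of $Y$ times shorter products. Also
$\xi/\la\theta\ra$ is a bounded combination of the two generators. The first bound
on $Y$ thus gives $n_m'\le C_m\sqrt F\,n_m/\la\theta\ra$, which proves (\ref{mom}).
The second bound then gives
$\|Y\chi_\theta\|_{H^2}\le C\sqrt F\la\theta\ra^{-7/4}\|\chi_0\|_{\Sigma^4}$, and
Duhamel's formula proves (\ref{free}).
\end{proof}

In (\ref{frame}) we have $|p_c|\le\theta$ and
$\la x\ra^{-1}\prec\la\xi\ra\la\theta\ra^{-2}$. Taking $y=Le/2$, we deduce for any $g$
\begin{equation}\label{decay}
\|\la x\ra^{-12}U^\natural(t,\tau)g\|_{H^1}\prec
\frac{\|g\|_{\Sigma^{13}}}{\la t-\tau\ra^{10}},\qquad
\|\la x\ra U^\natural(t,\tau)g\|\prec\la t-\tau\ra^2\|g\|_{\Sigma^1}.
\end{equation}
On $|x|<L/10$ we have $|\xi|\ge c\sqrt L\la\theta\ra^2$. So if $\tau$ is as in
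Proposition \ref{PG} $ii)$ and $e\cdot f(\omega\tau)\ge0.9$, then (\ref{mom}) with $m$
large gives
\begin{equation}\label{far}
\|U^\natural(t,\tau)R_0(\tau)\|_{H^1(|x|<L/10)}=O(F^\infty)\,\eps\,\la t-\tau\ra^{-10}.
\end{equation}

\subsection{A decomposition of the solution}

Let $I=[t_0,t_1]\subset[-T,T]$, and write
\[
U(t,t_0)\Phi(t_0)=\mu(t)\Phi(t)+w(t),\qquad\la\Phi,w\ra=0,\qquad
Z=\sup_I\|w\|+\eps\omega^{-1/2}.
\]
Thus $|\mu|^2+\|w\|^2=1$. We shall often use the identity
\begin{equation}\label{Green}
i\partial_t\la q,w\ra=\la\cD q,w\ra-\la q,\cD w\ra .
\end{equation}
Applied to $\Phi$ and to the full solution, it gives $i\dot\mu=\la R,w\ra$. Hence
\begin{equation}\label{weq}
\cD w=-\mu R+\nu\Phi,\qquad|\dot\mu|+|\nu|+\|\la x\ra^{12}\cD w\|\prec\eps .
\end{equation}
The length of $I$ may be close to $\eps^{-2}$, so small sources cannot be
discarded by integrating their norms. The next lemma gains a factor
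$\omega^{1/2}$ for sources that vary slowly. Put
\[
\|g\|_{\rm e}=\sum_{|\alpha|\le13}\|(1+e^{(|x|-2L)/20})\partial^\alpha g\|,\qquad
\|g\|_{\rm i}=\|g\|_{H^{-1}} .
\]
The interior norm $\|g\|_{\rm i}$ is used only for $g\in L^2$ supported in
$|x|\le L/20$. For either norm, let
\[
N_\bullet(g)=\sup_I\|g\|_\bullet+\omega^{1/2}\int_I\|\dot g\|_\bullet\,dt .
\]

\begin{lemma}\label{Lslow}
If $g\in C(I,L^2)$ is Lipschitz for $\|\cdot\|_\bullet$, then
\[
\int_I\la g,w\ra\,dt\prec\omega^{-1/2}Z\,N_\bullet(g).
\]
\end{lemma}

\begin{proof}
Split $I$ into a bounded number of intervals of two kinds. On the first kind,
$|f|\le1/80$. On the second, $e\cdot f\ge1/200$ for a fixed unit vector $e$. It is
enough to treat one of them, which we still call $[t_0,t_1]$. Its length is
$\prec1/\omega$. Let $M_\bullet$ be the supremum of $|\int\la g,w\ra|$ over
$N_\bullet(g)\le1$. Clearly $M_{\rm e}<\infty$.

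\emph{1. Inversion near the nucleus.} Let $\Pi=|\Phi\ra\la\Phi|$, and let $D\ge L/8$
satisfy $D|\cE|\le1/8$ on the interval. Since $\Phi\to\varphi$,
\[
K=H_0-\zeta(|x|/D)\,\cE\cdot x-\lambda+\Pi\ \ge\ \tfrac38-\tfrac14-o(1).
\]
So $K^{-1}$ is uniformly bounded from $H^{-1}$ to $H^1$. For $q=K^{-1}g$ we have
\[
g=\cD q+\Pi q+i\dot q+g',\qquad g'=(1-\zeta(|x|/D))\,\cE\cdot x\,q .
\]
Here $\la\Pi q,w\ra=0$ and $\dot q=K^{-1}(\dot g-\dot Kq)$, with $\|\dot K\|\prec\omega$.
By (\ref{Green}), (\ref{weq}) and $\eps/\omega\le\omega^{-1/2}Z$,
\begin{equation}\label{gg}
\int\la g-g',w\ra\prec\omega^{-1/2}Z\,N_\bullet(g).
\end{equation}
The potential in $K-\Pi$ exceeds $1/10$ for $|x|\ge10$, and $\Phi$ decays like
$e^{-|x|/8}$. Apply Agmon's identity \cite{Ag} to $(K-\Pi)q=g-\la\Phi,q\ra\Phi$. This
gives
\begin{equation}\label{Agmon}
\|e^{\delta\la x\ra}q\|_{H^1}\le C\|e^{\delta\la x\ra}g\|_{H^{-1}},\qquad0\le\delta\le1/10 .
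\end{equation}

For an interior source take $D=L/8$ and $\delta=1/10$. The right side of
(\ref{Agmon}) is at most $Ce^{L/200}\|g\|_{\rm i}$. In $|x|>L/20$, the equation for
$q$ has coefficients with bounded derivatives, and its right side is a multiple of
$\Phi$. Elliptic regularity on unit balls extends the weighted bound to all
derivatives of $q$ in $|x|\ge L/8$. The same argument applies to $\dot q$. Hence
$N_{\rm e}(g')\prec e^{L/200-L/80}N_{\rm i}(g)$, and
\begin{equation}\label{Mi}
M_{\rm i}\prec\omega^{-1/2}Z+e^{-L/200}M_{\rm e}.
\end{equation}

\emph{2. Intervals of the first kind.} Let $N_{\rm e}(g)\le1$, and take $D=10L$,
$\delta=1/20$. Then $\|g'\|\prec e^{L/10-L/2}\le\eps$. By (\ref{gg}),
$M_{\rm e}\prec\omega^{-1/2}Z$.

\emph{3. Intervals of the second kind.} Let $N_{\rm e}(g)\le1$ and
\begin{equation}\label{v}
v(t)=i\int_{t_0}^tU^\natural(t,\tau)g(\tau)\,d\tau,\qquad\cD v=g+W^\natural v .
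\end{equation}
By (\ref{decay}), $\|\la x\ra^{-12}v\|\prec1$. Writing $\|v\|^2$ as a double integral,
we also get $\|v\|^2\prec1/\omega$. So (\ref{Green}) and (\ref{weq}) give
$\int\la\cD v,w\ra\prec\omega^{-1/2}Z$. Split $W^\natural v=h+h'$, with
\[
h(t)=iW^\natural\int_0^{\min(t-t_0,\,\omega^{-1/12})}U^\natural(t,t-\sigma)\,g(t-\sigma)\,d\sigma .
\]
By Hardy's inequality, $W^\natural$ maps $H^1$ to $L^2$ and $L^2$ to $H^{-1}$. Hence
$\|h\|\prec1$ and $\|h'\|\prec\omega^{3/4}$. Furthermore
\[
\partial_t\,U^\natural(t,t-\sigma)=i\int_{t-\sigma}^tU^\natural(t,\tau)\,
(\dot\cE\cdot x+\dot\lambda)(\tau)\,U^\natural(\tau,t-\sigma)\,d\tau ,
\]
which has norm $\prec\omega\la\sigma\ra^3$ from $\Sigma^1$ to $L^2$. The three
contributions to $\omega^{1/2}\int\|\dot h\|_{\rm i}$ are therefore as follows. The
derivative of the propagator gives $\prec\omega^{1/6}$. The upper limit gives
$\prec\omega^{1/2}$. The derivative of $g$ gives
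$\prec\omega^{1/2}\int\|\dot g\|_{\rm e}$. Thus $N_{\rm i}(h)\prec1$, and
$M_{\rm e}\prec\omega^{-1/2}Z+M_{\rm i}$.

In both cases, (\ref{Mi}) now gives $M_{\rm e}+M_{\rm i}\prec\omega^{-1/2}Z$.
\end{proof}

\subsection{The reduced equation}

Let $t_j^\pm=(s_j\pm s_0)/\omega$ and $I_j=[t_j^-,t_j^+]$. Here $s_0>0$ is any fixed
number such that the $I_j$ are disjoint and $f(s_j)\cdot f(\omega t)\ge0.9$ on $I_j$.
The main part of the source is
\[
R_*=\zeta\big((1-|f|^2)F^{-2/3}\big)R_0=\beta_*(t)\,L^{-3/4}g_t(\xi).
\]
Its support in $\omega t$ shrinks to the points $s_j$. By (\ref{gauss}) and
(\ref{sizes}),
\begin{equation}\label{bG}
\int_\R\big|\,2\sqrt{\pi L}\,|\beta_*|^2-\Gamma\,\big|\,dt=o(\Lambda).
\end{equation}

\begin{proposition}\label{Pred}
$i)$ If $I$ meets the interior of no $I_j$, then $\sup_I\|w\|=o(\Lambda^{1/2})$.

\noindent$ii)$ If $I=I_j$, define $v$ by (\ref{v}) with $g=-\mu R_*$. Then, uniformly
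on $I_j$,
\[
\|w-v\|=o(\Lambda^{1/2}),\qquad\|v\|^2=1-|\mu|^2+o(\Lambda),\qquad
|\mu(t)|^2=\exp\Big(-\int_{t_j^-}^t\Gamma\Big)+o(\Lambda).
\]
\end{proposition}

\begin{proof}
In case $i)$ put $v=0$. In both cases $z=w-v$ vanishes at $t_0$, and
\[
\partial_t\|z\|^2=2\im\la\cD z,z\ra,\qquad\cD z=-\mu(R-R_*)+\nu\Phi-W^\natural v .
\]
We claim that each term contributes $O(F^\infty)Z^2$ to $\|z(t)\|^2$. Recall that
$\eps^2/\omega\le Z^2$, and note that $\omega^{1/2}\int|\dot\mu|\prec1$ by (\ref{sizes})
and (\ref{weq}).

By Section \ref{S4}, $N_{\rm e}(\mu(R_0-R_*))$ and $N_{\rm i}(\mu R_1)$ are
$O(F^\infty)\eps$. So Lemma \ref{Lslow} controls the pairing of the first term with
$w$. For its pairing with $v$, use $\|\la x\ra^{-12}v\|\prec\eps$. For the second term,
$\la\Phi,z\ra=-\la\Phi,v\ra=O(F^\infty)\eps$, by (\ref{far}) and the decay of $\Phi$.

In the third term $\la W^\natural v,v\ra$ is real, so only $\int\la W^\natural v,w\ra$
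matters. By (\ref{far}), $\|W^\natural v\|=O(F^\infty)\eps$, and the integral is
$O(F^\infty)\omega^{-1/2}Z^2$. For a second bound, split $W^\natural v=h+h'$ as in Step 3
above. Estimate $h$, and the part of $\dot h$ containing $\dot\mu$, by (\ref{far}). For
the part containing $\dot R_*$, use $\|\dot R_*\|_{\rm e}\prec\omega\eps$. We get
\[
N_{\rm i}(h)\prec\eps\,(O(F^\infty)+\omega^{1/6}),\qquad\|h'\|\prec\eps\,\omega^{3/4}.
\]
By Lemma \ref{Lslow}, the integral is $\prec(O(F^\infty)+\omega^{1/6})Z^2$. Use the
first bound if $\omega\ge F^N$ and the second otherwise. As $N$ is arbitrary, the claim
follows:
\begin{equation}\label{z}
\sup_I\|w-v\|=O(F^\infty)Z .
\end{equation}
With (\ref{sizes}), this proves $i)$.

In case $ii)$, extend $R_*$ by zero outside $I_j$. Then
\[
\|v(t)\|^2=2\re\int_{t_j^-}^t\int_0^\infty\overline{\mu(\tau)}\,\mu(\tau-\sigma)\,
\la R_*(\tau),U^\natural(\tau,\tau-\sigma)R_*(\tau-\sigma)\ra\,d\sigma\,d\tau .
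\]
Write the scalar product as
$\overline{\beta_*(\tau)}\beta_*(\tau-\sigma)\,\mathcal C(\tau,\sigma)$. Compute it from
(\ref{frame}), with $e=f(s_j)$ and $y=Lf(\omega\tau-\omega\sigma)/2$. Both profiles are
bounded in $H^2$ by (\ref{free}), and $\sqrt L|p_c|\ge0.9\,\sigma/\sqrt L$. Two
integrations by parts give $|\mathcal C|\le C\la\sigma/\sqrt L\ra^{-2}$. By
(\ref{bG}), the region $\sigma>M\sqrt L$ contributes $O(\Lambda/M)$.

Now let $\sigma\le M\sqrt L$, with $M$ fixed. Then $\theta\to0$ and
$\sqrt L\,p_c=e\,\sigma/\sqrt L+o(1)$. The centres of the two packets differ by
$o(\sqrt L)$. The constant phase is
\[
p_c\cdot y+\int(\lambda-p_c^2/2)=\frac\sigma2(|f|^2-1)+o(1)=o(1).
\]
So (\ref{gauss}) and (\ref{free}) give
\[
\mathcal C=\pi^{-3/2}\int e^{-|\xi|^2+i\sigma e\cdot\xi/\sqrt L}\,d\xi+o(1)
=e^{-\sigma^2/4L}+o(1).
\]
Over such a lag, $\mu$, $\log\beta$ and the cutoff in $R_*$ vary by $o(1)$; indeed
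$\partial_t\log\beta=o(\gamma)$ near the maxima of $|f|$. Since
$2\int_0^\infty e^{-\sigma^2/4L}d\sigma=2\sqrt{\pi L}$, letting $M\to\infty$ and using
(\ref{bG}) we find
\[
\|v(t)\|^2=\int_{t_j^-}^t\Gamma|\mu|^2\,d\tau+o(\Lambda).
\]
With (\ref{z}) this shows that $Z\le C\Lambda^{1/2}$, and then that
$\|w-v\|=o(\Lambda^{1/2})$. Hence
$1-|\mu(t)|^2=\int_{t_j^-}^t\Gamma|\mu|^2+o(\Lambda)$. Gronwall's inequality and (h4)
conclude the proof.
\end{proof}

\subsection{The emitted waves and proof of Theorem \ref{Th}}

Let $\mu_j$ and $v_j$ be the values of $\mu$ and $v$ at $t_j^+$. The field may bring
$v_j$ back to the origin in the plane of polarization. We show that it escapes
nevertheless, along the axis $x_3$ of the beam. For the next lemma, translate time so
that $s_j=0$, and write $t_+=s_0/\omega$.

\begin{lemma}\label{Lesc}
For each fixed $\delta\in(0,1)$, both quantities
\[
\|1_{|x_3|\ge\delta^{-1}\sqrt F\,t_+}\,v_j\|^2,\qquad
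\sup_{t\ge t_+}\|1_{|x_3|\le\delta\sqrt F\,t}\,U(t,t_+)v_j\|^2
\]
are at most $(C\delta^{1/2}+o(1))\Lambda$, with $C$ independent of $\delta$ and $s_0$.
\end{lemma}

\begin{proof}
\emph{1. Reduction to single packets.} We have
$v_j=-i\int\mu\beta_*h_\tau\,d\tau$, where $h_\tau$ is the packet $L^{-3/4}g_\tau$
propagated by $U^\natural(t_+,\tau)$. Put
$\eta_\tau=\sqrt L\,e\cdot(p-\int_\tau^{t_+}\cE)$, with $e=f(0)$. For each value of $p$,
$\int_{I_j}\la\eta_\tau\ra^{-2}d\tau\le C\sqrt L$. By (\ref{free}),
$\|\la\eta_\tau\ra^2h_\tau\|\le C$. Let $O$ be an operator which is uniformly bounded,
together with its first two commutators with $\sqrt L\,e\cdot p$. The Cauchy--Schwarz
inequality in $\tau$ at fixed $p$, and (\ref{bG}), give
\begin{equation}\label{Bessel}
\|Ov_j\|^2\le C\sqrt L\int|\beta_*|^2\,\|\la\eta_\tau\ra Oh_\tau\|^2\,d\tau
\le C\Lambda\sup_\tau\|Oh_\tau\| .
\end{equation}
The supremum is over the support of $\beta_*$, where $\omega\tau=o(1)$.

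By (\ref{free}), the profile of $h_\tau$ evolves freely, up to a phase and an error
$O(\sqrt F)$. For the free motion, $p_3/\sqrt F$ acts on $g_\tau$ as $\eta_3$, and
$x_3/(\sqrt Ft_+)$ acts as $(\xi_3+F(t_+-\tau)\eta_3)/(Ft_+)$. Since
$Ft_+=s_0/\gamma\to\infty$, the second operator tends to $\eta_3$ in the strong
resolvent sense. The $g_\tau$ lie in a compact subset of $L^2$, and their Fourier
transforms are bounded in the Schwartz space. So (\ref{Bessel}) proves the first
estimate.

Set $p_0=\delta\sqrt F$, $X=x_3/(p_0t)$, $P=p_3/p_0$, $J=1-\zeta$, and
\[
B(t)=\sum_\pm J(\pm X)J(\pm P/2)J(\pm X),\qquad
\tilde v(t)=U(t,t_+)1_{|P|\ge4}\,v_j .
\]
Then $0\le B(t)\le1_{|x_3|\ge p_0t}$. The argument just given also shows that
\begin{equation}\label{init}
\|v_j-\tilde v(t_+)\|^2\le(C\delta^{1/2}+o(1))\Lambda,\qquad
\|(1-B(t_+))\tilde v(t_+)\|^2=o(\Lambda).
\end{equation}
It remains to show that $\la\tilde v,B\tilde v\ra$ decreases by at most
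$(\delta+o(1))\Lambda$ after $t_+$.

\emph{2. The derivative of $B$.} We have $[X,P]=i\hbar$ with $\hbar=1/(p_0^2t)\to0$.
The operator $t(\partial_tB+i[p_3^2/2,B])$ is a semiclassical pseudodifferential
operator of order one. Its principal symbol is $2JJ'(X)(P-X)J(P/2)$, plus the same
term at $(-X,-P)$. This symbol is nonnegative, because $X\le2\le P$ on the support of
the first term. By the sharp G\aa rding inequality \cite{Zw}, a symmetric operator of
order one with nonnegative principal symbol is bounded below by $-C\hbar$. Thus
\begin{equation}\label{Gar}
\partial_tB+i[p_3^2/2,B]\ge-C(p_0t)^{-2}.
\end{equation}
By (h2), the field term commutes with $B$. Because of the factors $J(\pm X)$, we may
replace $V$ by $V_t=J(2|X|)V$ in the commutator. Let $x_\perp=(x_1,x_2)$. The operator
$[V_t,J(\pm P/2)]$ acts at fixed $x_\perp$, with norm at most
\begin{equation}\label{force}
\frac C{p_0}\sup_{x_3}|\partial_3V_t|\le\frac C{p_0^2t\,(p_0t+|x_\perp|)} .
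\end{equation}
So the total decrease of $\la\tilde v,B\tilde v\ra$ after a time $s_*/\omega$ is at most
$C\sqrt\kappa\,\delta^{-3}s_*^{-1}\Lambda$. Using (h3), fix $s_*$ so that this is at most
$\delta\Lambda$.

\emph{3. The recollisions.} Let $t_+\le t'\le t\le s_*/\omega$. Constants may now
depend on $\delta,s_0,s_*$. Put $\chi=\zeta(2\omega|x_\perp|)$ and
\[
\Theta(t',t)=J(\omega|\hat x|),\qquad
\hat x=x_\perp+(t-t')p_\perp+\int_{t'}^t(t-\sigma)\cE(\sigma)\,d\sigma .
\]
As a function of $t'$, $\Theta$ is conserved by the dynamics without $V$. It acts only
on $x_\perp$, and $0\le\Theta\le1$. Moreover $[V_{t'},\Theta]=O(\omega\gamma)$ and
$[\chi,\Theta]=O(\omega)$. The right side of (\ref{Gar}) is $O(\omega\gamma)$. That of
(\ref{force}) is $O(\omega)$ everywhere, and $O(\omega\gamma)$ where $\chi\ne1$.
Therefore
\begin{equation}\label{Heis}
\partial_{t'}\la\tilde v,B\Theta\tilde v\ra\ge
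-C\omega\big(\|\chi\tilde v(t')\|^2+\gamma\Lambda\big),
\end{equation}
and the same holds with $\Theta$ replaced by $1$. In integrated form, these
inequalities extend by density to all $L^2$ solutions.

Since $\chi^2+B\,\Theta(t,t)\le1$, integration of (\ref{Heis}) and (\ref{init}) give
\begin{equation}\label{Gron}
\|\chi\tilde v(t)\|^2\le C\Lambda^{1/2}\|(1-\Theta(t_+,t))v_j\|+o(\Lambda)
+C\omega\int_{t_+}^t\|\chi\tilde v\|^2\,dt' .
\end{equation}
Fix $s=\omega t$. On the freely evolved packet, $\omega\hat x$ at $t'=t_+$ has spread
$O(\sqrt F)$ around the point
\[
\gamma^{-1}\Big(\int_0^s(s-\sigma)f(\sigma)\,d\sigma+o(1)\Big).
\]
The integral is analytic in $s$ and not identically zero, so it has finitely many zeros
in $[s_0,s_*]$. For every other $s$, (\ref{Bessel}) gives
$\|(1-\Theta(t_+,t))v_j\|=o(\Lambda^{1/2})$. Gronwall's inequality and dominated
convergence in (\ref{Gron}) yield
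$\omega\int_{t_+}^{s_*/\omega}\|\chi\tilde v\|^2=o(\Lambda)$. By (\ref{Heis}) with
$\Theta=1$, the decrease of $\la\tilde v,B\tilde v\ra$ on $[t_+,s_*/\omega]$ is
$o(\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th}]
Fix $\delta\in(0,1)$. If $n\ge2$, take $s_0<\delta^2\min_j(s_{j+1}-s_j)$. Use
(\ref{Cook}) and (\ref{ends}) for $|t|\ge T$. In between, apply Proposition \ref{Pred}
successively on the intervals cut out by the points $t_j^\pm$. Outside the intervals
$I_j$ this gives
\begin{equation}\label{final}
\psi(t)=\alpha(t)\Phi(t)+\Xi(t)+o(\Lambda^{1/2}),\qquad
\Xi(t)=\sum_{t_j^+\le t}\alpha_j\,U(t,t_j^+)v_j ,
\end{equation}
where $\Phi$ is replaced by $\varphi$ for $|t|\ge T$. Here $|\alpha_j|=\prod_{i<j}|\mu_i|$
and, by (\ref{sizes}), $|\alpha(t)|^2=a(t)+o(\Lambda)$. Inside $I_j$ there is the
additional term $\alpha_jv(t)$.

$i)$ We have $\Phi\to\varphi$ and $\la\Phi,v\ra\to0$. Since $\sqrt F/\omega\to\infty$,
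Lemma \ref{Lesc} gives
$|\la\varphi,\Xi(t)\ra|\le(C\delta^{1/4}+o(1))\Lambda^{1/2}$ for all $t$. Let $F\to0$ and
then $\delta\to0$.

$ii)$ Let $i<j$. By our choice of $s_0$, Lemma \ref{Lesc} places $U(t_j^+,t_i^+)v_i$ and
$v_j$ in disjoint regions of $x_3$, up to the stated errors. Their scalar product is
thus at most $(C\delta^{1/4}+o(1))\Lambda$ in modulus. With an error of the same size,
for $t\ge T$,
\[
\|\Xi(t)\|^2\simeq\sum_j|\alpha_j|^2(1-|\mu_j|^2)=1-\prod_j|\mu_j|^2\simeq1-e^{-\Lambda}.
\]
Lemma \ref{Lesc} also bounds $\limsup_{t\to\infty}\|1_{|x|\le r}\Xi(t)\|^2$ by
$(C\delta^{1/2}+o(1))\Lambda$, uniformly in $r$. Apply the projections $1_{|x|>r}$ and
$1-|\varphi\ra\la\varphi|$ to (\ref{final}). We find that $P_{\rm ion}$ and $1-A(\infty)$
both differ from $1-e^{-\Lambda}$ by at most $(C\delta^{1/4}+o(1))\Lambda$. By (h4),
$\Lambda\le C(1-e^{-\Lambda})$, and $\delta$ is arbitrary.

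$iii)$ Let $\Lambda_0=\int\Gamma_0(|\cE|)\,dt$. The function $k$ is bounded, so
$\Lambda/\Lambda_0\to1$ when $\kappa\to0$, and the first assertion follows from $ii)$.
If the $d_j$ are nonzero, Laplace's method gives (\ref{Laplace}), and the same formula
without the factors $e^{\kappa k(s_j)}$ for $\Lambda_0$. At a maximum,
$d_j=-f\cdot f''-|f'|^2$, so
\[
k(s_j)=\frac{d_j}{15}+\frac{2|f'(s_j)|^2}{45}>0 .
\]
Along any sequence with $\kappa\ge\kappa_0>0$, we therefore have $\Lambda\to0$ and
$\liminf\Lambda/\Lambda_0>1$. By $ii)$, the ratio of $P_{\rm ion}$ to (\ref{ADK}) does
not tend to $1$.
\end{proof}

\end{document}
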